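\documentclass[12pt]{amsart}
\usepackage{enumerate}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\Eb{\mathbb{E}}
\newcommand\Pb{\mathbb{P}}
\newcommand\Zb{\mathbb{Z}}
\newcommand\Gb{\mathbb{G}}
\newcommand\Gc{\mathcal{G}}
\newcommand\Ec{\mathcal{E}}
\newcommand\Mc{\mathcal{M}}
\newcommand\Nc{\mathcal{N}}
\newcommand\Xc{\mathcal{X}}
\newcommand\Oc{\mathcal{O}}
\newcommand\one{\mathbf{1}}
\newcommand\al{\alpha}
\newcommand\be{\beta}
\newcommand\de{\delta}
\newcommand\si{\sigma}
\newcommand\eps{\varepsilon}
\newcommand\sm{\setminus}
\DeclareMathOperator{\df}{def}

\title[Exact structures from approximate ones]{Exact structures from approximate ones\\in random regular graphs}
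\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Factors, colorings, orientations and star decompositions of a regular graph can all be described as labelings that satisfy a fixed local rule at every vertex. In a random $d$-regular graph on $N$ vertices it is often much easier to satisfy the rule at all but $o(N)$ vertices. The remaining gap has been closed problem by problem, typically by small subgraph conditioning or by flows.

We close it for an arbitrary local rule and every $d\geq 3$. If approximate solutions can be made to agree with most of a sparse random prescription, then asymptotically almost surely there is an exact solution, unless a divisibility condition or a short cycle forbids it.

It follows that every local problem with a factor of iid solution on the regular tree is exactly solvable on almost all regular graphs of large girth and suitable order. It also follows that the exponential rate of the second moment suffices for existence proofs, with no need for small subgraph conditioning. As an example, we determine all $d$ and $\ell$ for which random $d$-regular graphs decompose into paths of length $\ell$.
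\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Fix $d \geq 3$ and write $\Gc_{N,d}$ for a graph drawn uniformly from the simple $d$-regular graphs on $\{1,\ldots,N\}$. An event holds \emph{asymptotically almost surely} (a.a.s.) if its probability tends to $1$ as $N\to\infty$.

Many questions about $\Gc_{N,d}$ ask for a structure that is correct at every single vertex. Decompositions into $k$-stars are a good example. Delcourt, Greenhill, Isaev, Lidick\'y and Postle \cite{DGILP} found them for $d/2<k\leq d/2+\frac16\log d$. They used the small subgraph conditioning method \cite{RW,Janson}, which requires the second moment up to a factor $1+o(1)$, together with the effect of cycles of every length. For large $d$, Harangi \cite{Harangi} came within one of the largest possible $k$ by splitting the task in two. He started from an approximate object, a nearly maximum independent set, and completed it to an exact decomposition with an orientation theorem. See \cite{GH} for a further use of this strategy, and \cite{CH} for the independence ratio in all degrees $d\geq20$.

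There are general tools for the first half of this strategy. Local algorithms and factors of iid give structures with $o(N)$ errors \cite{Lyons,BS}, and so does a second moment estimate on the exponential scale combined with concentration \cite{Frieze}. The second half rests on the max-flow min-cut theorem, which has no counterpart for most local structures. We show that in random regular graphs the completion can be carried out for all of them at once, provided that the approximate solutions have some room to spare.

\begin{definition}
A \emph{local rule} $\Pi=(A,F)$ consists of a finite set $A$ of labels with an involution $a\mapsto\bar a$, and a nonempty set $F\subseteq A^d$ of \emph{tiles}. We assume that $F$ is invariant under permutations of the coordinates and that every label occurs in a tile.

A \emph{labeling} $x$ of a $d$-regular graph gives a label to each half-edge, so that the two halves of every edge receive conjugate labels $a,\bar a$. We number the half-edges at each vertex $v$ and write $x_v\in A^d$ for their labels. The vertex $v$ is a \emph{defect} if $x_v\notin F$. A \emph{solution} is a labeling without defects.
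\end{definition}

For factors and edge colorings the involution is the identity. For $k$-star decompositions it exchanges two labels ``in'' and ``out'', and the number of ``out'' entries in a tile is a multiple of $k$. For vertex colorings a label records the colors at both ends of the edge. Conditions of any bounded radius can be encoded similarly; see Section~\ref{sec:fiid}.

There are two obvious obstructions to a solution. For a tuple $p$ of labels, let $[p]\in\Zb^A$ count the occurrences of each label in $p$. We call $N$ \emph{admissible} if there are integers $m_\si$ and $m_a$, of any sign, with
\begin{equation} \label{eq:adm}
\sum_{\si\in F} m_\si=N \quad\text{and}\quad \sum_{\si\in F} m_\si[\si]=\sum_{a\in A} m_a[a,\bar a].
\end{equation}
Counting the labels by vertices and by edges shows that this is necessary. Next, write $a\to b$ if some tile begins with $(\bar a,b)$. A length $\ell\geq3$ is \emph{blocked} if this digraph has no closed walk of length $\ell$. A graph containing a cycle of blocked length has no solution. For $k$-stars with $d/2<k<d$, admissibility means $2k\mid dN$, and no length is blocked.

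A \emph{pin} is a pair $(v,\si)$ of a vertex and a tile, and $x$ \emph{obeys} it if $x_v=\si$. \emph{Random pins} are always uniform, and independent of each other and of the graph.

\begin{definition} \label{def:flex}
The rule $\Pi$ is \emph{flexible} if for every $\eps>0$ there is $c\in(0,1)$ such that the following holds for every $\gamma>0$ and all large $N$. With probability at least $1-\eps$, some labeling of $\Gc_{N,d}$ has at most $\gamma N$ defects and obeys all but at most $\eps cN$ of $\lfloor cN\rfloor$ random pins.
\end{definition}

This condition does not notice $o(N)$ errors of any kind. Nevertheless it leaves room for no obstruction besides the two above.

\begin{theorem} \label{thm:main}
Let $d\geq3$ and let $\Pi$ be a flexible local rule. Then only finitely many lengths are blocked. As $N\to\infty$ through admissible values, a.a.s.\ $\Gc_{N,d}$ has a solution if and only if it has no cycle of blocked length. In particular,
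\[ \Pb\big(\Gc_{N,d}\text{ has a solution}\big)\longrightarrow \prod_{\ell\ \mathrm{blocked}}\exp\left(-\frac{(d-1)^\ell}{2\ell}\right). \]
Moreover, for every $m$ there is $r$ such that the following holds a.a.s. If there is no cycle of blocked length, then for every set $S$ of at most $m$ vertices, every defect-free labeling of the $r$-neighborhood of $S$ agrees on $S$ with some solution.
\end{theorem}

The general sources of approximate solutions mentioned above produce flexible rules. By a \emph{locally checkable problem} we mean a finite set of vertex labels and a list of permitted labeled balls, of some fixed radius, in the $d$-regular tree $T_d$. A \emph{factor of iid} is a measurable, automorphism-equivariant function of iid seeds on the vertices of $T_d$.

\begin{corollary} \label{cor:fiid}
Suppose that a locally checkable problem has a factor of iid solution on $T_d$. Then there are positive integers $m$ and $g$ such that, as $N\to\infty$ with $m\mid N$, a uniformly random $N$-vertex $d$-regular graph of girth at least $g$ a.a.s.\ has an exact solution.
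\end{corollary}

The factor need not be finitary, and nothing is assumed about how fast it can be approximated by rules of bounded radius.

For a distribution $\nu$ on $d$-tuples of labels, let $\nu_1$ be the law of a uniformly chosen coordinate, and set
\[ \Sigma(\nu)=H(\nu)-\frac d2H(\nu_1), \]
where $H$ is the Shannon entropy. We call $\nu$ \emph{balanced} if it is permutation-invariant and $\nu_1$ is invariant under conjugation. A coupling of $\nu$ with itself is viewed as a distribution on $d$-tuples over $A\times A$, with conjugation acting on both entries.

\begin{corollary} \label{cor:moment}
Let $\nu$ be a balanced distribution with support $F$. Each of the following conditions implies that $\Pi$ is flexible, and hence implies the conclusions of Theorem~\ref{thm:main}.
\begin{enumerate}[(a)]
\item We have $\Sigma(\lambda)<2\Sigma(\nu)$ for every balanced coupling $\lambda\neq\nu\otimes\nu$ of $\nu$ with itself.
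\item The graph on $A$ that joins labels occurring in a common tile is connected, and for every $f\colon A\to[0,\infty)$,
\begin{equation} \label{eq:first}
\Eb_\nu\, f(\si_1)\cdots f(\si_d)\leq\big(\Eb_\nu\, f(\si_1)^2\big)^{d/2}.
\end{equation}
\end{enumerate}
\end{corollary}

Condition (a) says that the exponential rate of the second moment is maximized only by independent pairs. This is the maximization step of proofs such as those in \cite{DGILP,GIL}. The corollary makes the other steps of such proofs unnecessary for existence, and it allows the Hessian at the maximum to be singular. Condition (b) involves only one copy of the structure. It gives a short proof of the following counterpart of the star problem.

\begin{corollary} \label{cor:paths}
Let $d\geq3$ and $\ell\geq2$, and let $N\to\infty$ with $2\ell\mid dN$. Then $\Gc_{N,d}$ a.a.s.\ has an edge decomposition into paths of length $\ell$ if and only if $d$ is even or $\ell\leq d$.
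\end{corollary}

For deterministic regular graphs this question goes back to Kotzig. See \cite{MMPS} for approximate decompositions, and \cite{BMOW} for degrees divisible by $\ell$ under girth assumptions.

Theorem~\ref{thm:main} does not decide whether approximate solutions exist, and flexibility is only a sufficient condition. Unlike small subgraph conditioning, the theorem gives no limit law for the number of solutions. It also does not address global requirements such as connectivity.

The closest result we know of concerns random $k$-SAT, where the thresholds for exact and approximate satisfiability were recently shown to coincide; see \cite{Panchenko}, and \cite{Gamarnik} for the work of Carenini and OpenAI on the existence of the threshold. There one can give up a small proportion of the clauses. In our setting every edge has to be kept, and a rule may have conservation laws such as \eqref{eq:adm}.

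\subsection*{Proof outline}
We measure a set of labelings by a quantity $Z$, which records how likely the set is to contain a labeling that obeys many random pins. It depends on an accuracy parameter $\de$, and imposing one random pin halves $Z$ with probability $\Oc(\de)$. The main step improves this on random regular graphs. For any fixed $L$, the labels around a random vertex can be rewritten, at the cost of a constant factor in $Z$, except with probability $\Oc(\de^L)$.

To see why, cut out a large ball around the vertex, together with some random vertices and edges. The loose ends of the remaining graph are exchangeable. Hence any two of them behave like the two sides of a random edge, and any $d$ of them like the surroundings of a random vertex. Random edges and vertices can be relabeled freely, with at most $L$ exceptions. A deterministic lemma then shows that the boundary of the ball can be relabeled freely too, subject to the conservation laws and again with at most $L$ exceptions. In a deep ball, $L$ boundary labels impose nothing on the center.

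We use this in two ways: to cancel bounded groups of defects, and to replace $\de$ by $\de^2$. After $\Oc(\log\log N)$ rounds no defect is left.

Some ingredients are borrowed. Random pinning is used to control short relations among variables in \cite{CEGHR}, and adding random constraints to probe a solution set is central to the work on $k$-SAT. Lemma~\ref{lem:chain} is a bounded-size form of the spread argument for sunflowers \cite{ALWZ}. Expressing divisibility by a lattice is standard in design theory \cite{Keevash}.

\subsection*{Notations}
The number of defects of $x$ is $\df(x)$. A labeling of a vertex set $W$ labels all half-edges at $W$, with conjugate labels on the edges of the induced subgraph $G[W]$. We write $x_W$ for the restriction of $x$. We fix a tile $\si_0$. The symbol $\equiv$ denotes congruence modulo the subgroup $\Lambda\subseteq\Zb^A$ generated by
\[ [\si]-[\si']\quad(\si,\si'\in F)\qquad\text{and}\qquad[a,\bar a]-[b,\bar b]\quad(a,b\in A). \]
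Implied constants may depend on $\Pi$ and on parameters declared fixed, but never on $N$, $\de$, $J$ or the weights introduced in Section~\ref{sec:pliable}.

\subsection*{Organization of the paper}
The deterministic lemmas are in Section~\ref{sec:det}, and the facts we need about $\Gc_{N,d}$ are in Section~\ref{sec:rrg}. Section~\ref{sec:pliable} establishes the relabeling step, and Section~\ref{sec:main} deduces Theorem~\ref{thm:main}. The three corollaries are proved in Section~\ref{sec:specific}.

\section{Rearranging labels} \label{sec:det}

Let $X$ be a finite set. We call the elements of $A^X$ \emph{patterns}. A \emph{cell} of a pattern is either an ordered pair of distinct elements of $X$ that carry conjugate labels, or an ordered $d$-tuple of distinct elements that carry a tile. A \emph{move} at a cell replaces its labels by any conjugate pair or any tile, respectively. Moves preserve $[p]$ modulo $\Lambda$.

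\begin{definition}
A function $\chi\colon A^X\to\{0,1\}$ is \emph{$(L,K)$-tame} if the following holds for every pattern $p$ and every family of at most $K$ disjoint cells of $p$. One can set aside at most $L$ of these cells so that no combination of moves at the others changes the value of $\chi$.
\end{definition}

The exceptional cells may depend on the pattern, so we cannot simply perform one move after another. The point of the next lemma is that the number of exceptions stays $L$, however large $M$ is.

\begin{lemma} \label{lem:exchange}
For all $L$ and $M$, every sufficiently large $K$ has the following property. Let $\chi$ be $(L,K)$-tame, let $B\subseteq X$ have at most $M$ elements, and let $p$ be a pattern in which every label occurs at least $K$ times outside $B$. Then there is $I\subseteq B$ with $|I|\leq L$ such that $\chi(p')=\chi(p)$ whenever $p'$ differs from $p$ only on $B\sm I$ and $[p']\equiv[p]$.
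\end{lemma}

\begin{proof}
We first show that most sequences of moves are harmless.

\begin{claim*}
For every $\ell\geq0$ and $\eps>0$ there is $n=n(\ell,\eps)$ such that the following holds if $K\geq n$. Let $q$ be a pattern and let $X_1,\ldots,X_n\subseteq X$ be disjoint. For each $j$, take a sequence of at most $\ell$ moves inside $X_j$, starting from $q$. Then at most $\eps n$ of these sequences change the value of $\chi$.
\end{claim*}

We use induction on $\ell$, the case $\ell=0$ being trivial. Let $n'=n(\ell-1,\eps/2)$ and let $n$ be much larger. Choose a uniform $n'$-element set $T\subseteq\{1,\ldots,n\}$ and a uniform $j\in T$. Let $q_1$ arise from $q$ by the first move of every sequence indexed by $T$. Let $q_2$ arise from $q_1$ by the rest of the $j$-th sequence, and let $q_3$ arise from $q$ by the $j$-th sequence alone.

Tameness at $q$ gives $\Pb(\chi(q_1)\neq\chi(q))\leq Ln'/n$. Conditioning on $T$, the induction hypothesis gives $\Pb(\chi(q_2)\neq\chi(q_1))\leq\eps/2$. Finally, $q_2$ arises from $q_3$ by the first moves indexed by $T\sm\{j\}$. Conditioning on $j$, tameness at $q_3$ gives $\Pb(\chi(q_2)\neq\chi(q_3))\leq Ln'/(n-1)$. For large $n$ the three bounds add up to at most $\eps$, which proves the claim.

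Next, let $s,s'$ be tuples of the same length, at most $M$, with $[s]\equiv[s']$. We can turn $s$ into $s'$ by moves, using spare elements that regain their labels at the end. Indeed, write $[s']-[s]$ as a sum of generators of $\Lambda$, and realize each generator by a move on unused spares. What remains is to permute the labels. To transpose two elements $y,y'$ with labels $a,b$, take a further spare $z$ with label $\bar a$, change $(y,z)$ to $(b,\bar b)$, and then change $(y',z)$ to $(a,\bar a)$. There are finitely many pairs $s,s'$, so for some $\ell=\ell(M)$ it suffices to have $\ell$ moves and $\ell$ spares of each label.

Take $\eps<|A|^{-M}$ and $n=n(\ell,\eps)$. For large $K$ there are disjoint sets $X_1,\ldots,X_n\subseteq X\sm B$, each consisting of $\ell$ spares of every label and, for every $i\in B$, a \emph{mate} with label $\bar p_i$. Let $y\in A^B$ satisfy $[y]\equiv[p_B]$. Write $p^y$ for $p$ with $p_B$ replaced by $y$. Write $p^{y,j}$ for $p^y$ with the labels of the mates in $X_j$ replaced by $\bar y$.

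Since $[y]+[\bar y]\equiv[p_B]+[\bar p_B]$, we have $[\bar y]\equiv[\bar p_B]$. So $p^{y,j}$ arises from $p^y$ by at most $\ell$ moves inside $X_j$. By the claim and the choice of $\eps$, there is one $j$ with $\chi(p^{y,j})=\chi(p^y)$ for all such $y$. The elements of $B$ and their mates in this $X_j$ form disjoint cells of $p$. Tameness gives $I\subseteq B$ with $|I|\leq L$ such that $\chi(p^{y,j})=\chi(p)$ whenever $y_I=p_I$. This set $I$ has the required property.
\end{proof}

We say that $\Pi$ is \emph{mixing} if there is $m_0\geq1$ such that the digraph $\to$ has a walk of every length $m\geq m_0$ from any label to any other. A pair $W_0\subseteq W$ of vertex sets is a \emph{collar} of depth $R$ if $G[W]$ arises from $G[W_0]$ by attaching a separate $(d-1)$-ary tree with $R$ levels to every half-edge that leaves $W_0$. The \emph{boundary} of the collar consists of the half-edges that leave $W$.

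Every label occurs in a tile, in any position we like. Hence a labeling can always be extended \emph{greedily} along a tree without creating defects.

\begin{lemma} \label{lem:tree}
Suppose that $\Pi$ is mixing, let $L\geq1$, and set $R=Lm_0+1$. Let $(W_0,W)$ be a collar of depth $R$, let $\xi$ be a labeling of $W$, and let $I$ be a set of at most $L$ boundary half-edges. Then every defect-free labeling of $W_0$ extends to a labeling $\xi'$ of $W$ that agrees with $\xi$ on $I$ and satisfies $\xi'_v=\xi_v$ at each of its defects $v$.
\end{lemma}

\begin{proof}
The paths from $W_0$ to $I$ have fewer than $L$ branching vertices outside $W_0$. So there are $m_0$ consecutive levels $s+1,\ldots,s+m_0<R$ without one. Extend the given labeling greedily up to level $s$. Keep $\xi$ on the entire subtrees rooted at the path vertices of level $s+m_0+1$. The paths cross the intermediate levels in disjoint segments of $m_0$ vertices, and mixing lets us give these vertices tiles that fit at both ends. The remaining subtrees contain no element of $I$, and we label them greedily.
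\end{proof}

\section{Random regular graphs and counting} \label{sec:rrg}

\subsection{Short cycles and expansion}
Let $\Gb_{N,d}$ be the configuration model, a uniform pairing of the $dN$ half-edges. It is simple with probability bounded away from $0$, and conditioned on being simple it gives $\Gc_{N,d}$. The numbers of cycles of lengths $\ell=3,4,\ldots$ in $\Gc_{N,d}$ have bounded expectations and converge to independent Poisson variables with means $(d-1)^\ell/(2\ell)$. For fixed $M$, the graph is a.a.s.\ \emph{$M$-sparse}, meaning that no set of at most $M$ vertices spans more edges than vertices. All this can be found in \cite{Wormald}. By Friedman's theorem \cite{Friedman}, a.a.s.\ the adjacency matrix has norm at most $2\sqrt{d-1}+o(1)$ on the vectors orthogonal to the constants.

\begin{lemma} \label{lem:collar}
For all $k$ and $R$ there is $M$ such that in a simple $M$-sparse $d$-regular graph, every set $S$ of at most $k$ vertices has a collar $(W_0,W)$ of depth $R$ with
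\begin{equation} \label{eq:around}
S\subseteq W_0,\qquad |W|\leq M,\qquad\text{every component of $G[W]$ meets $S$.}
\end{equation}
If the graph has no cycle of blocked length, then $W_0$ has a defect-free labeling.
\end{lemma}

\begin{proof}
Start with $W_0=S$. If its $R$-neighborhood is not a collar, then some vertex at distance at most $R$ has two neighbors in the previous level, or some level contains an edge. Adding shortest paths to $W_0$, with at most $2R$ new vertices, then decreases the number of vertices minus the number of edges of $G[W_0]$. This difference starts at most $k$ and, for large $M$, stays nonnegative. So the process stops within $k$ steps. Each component of $G[W_0]$ has at most one cycle; we label the cycle first and continue greedily.
\end{proof}

\begin{lemma} \label{lem:mixing}
Every flexible rule is mixing. In particular, it has finitely many blocked lengths.
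\end{lemma}

\begin{proof}
Use Definition~\ref{def:flex} with $\eps=1/(4|F|)$. A.a.s.\ each tile is pinned at no fewer than $cN/(2|F|)$ distinct vertices. We therefore obtain a sequence of graphs satisfying Friedman's bound, with labelings $x$ that have $o(N)$ defects and use every tile $\Omega(N)$ times. A symmetrized limit of the tile frequencies is a balanced distribution $\nu$ with support $F$.

The Markov chain that steps from $a$ to $b$ with probability $\nu(\si_2=b\mid\si_1=\bar a)$ has digraph $\to$. Its stationary distribution $\nu_1$ has full support, so it has no transient states. If $\Pi$ is not mixing, the chain has several closed classes or is periodic. In either case there are a nonconstant $f\colon A\to\mathbb C$ and $|\omega|=1$ with $f(b)=\omega f(a)$ whenever $a\to b$.

For a tile $\si$ and $i\neq j$ this gives $f(\si_j)=\omega f(\bar\si_i)$. As $d\geq3$, the function $f$ is constant on the entries of $\si$. Let $g(v)$ be this constant for the tile $x_v$, and let $g(v)=0$ at defects. Then $g(v')=\omega g(v)$ whenever $v,v'$ are adjacent non-defects. So the adjacency matrix maps $g$ to $\omega dg$, up to an error of norm $o(\sqrt N)$. But the component of $g$ orthogonal to the constants has norm $\Omega(\sqrt N)$, contradicting Friedman's bound.
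\end{proof}

\subsection{Counting labelings}
The \emph{type} of a labeling $x$ is the empirical distribution of the tuples $x_v$. For any type $\rho$ that occurs on some pairing, Stirling's formula gives the standard estimate
\begin{equation} \label{eq:count}
\Eb\,\#\{\text{labelings of $\Gb_{N,d}$ of type $\rho$}\}=\exp\big(N\Sigma(\rho)+\Oc(\log N)\big);
\end{equation}
see \cite{BS} or \cite[Section 2.4]{CH}. It applies to pairs of labelings as well, by using the labels $A\times A$. We need it only in Section~\ref{sec:specific}.

\section{Pliable collars} \label{sec:pliable}

In this section $\Pi$ is mixing. Let $0<\de<1$, and let $0\leq J\leq N$ be an integer. A \emph{weight} is a function $w\colon(A^d)^N\to[0,1]$. Define
\[ P_j(w)=\Eb\max\{w(x): x\text{ obeys $j$ random pins}\},\qquad Z(w)=\frac1\de+\sum_{j=0}^Je^{\de j}P_j(w), \]
where the expectation is over the pins and $\max\emptyset=0$. No graph is involved in this definition. Clearly $Z$ is monotone and subadditive, and
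\[ sZ(w)\leq Z(sw)\leq1/\de+sZ(w)\qquad\text{for }0\leq s\leq1. \]

\begin{lemma} \label{lem:Z}
Let $w$ be a weight.
\begin{enumerate}[(a)]
\item If $w$ does not depend on $x_v$, then $Z(w\one_{x_v=s})\geq Z(w)/16$ for every $s\in A^d$.
\item Let $w'$ be the restriction of $w$ to the $x$ that obey $\theta$ random pins. Then $Z(w')<Z(w)/2$ with probability at most $2\de\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $r_i$ be the contribution to $P_i(w)$ from the event that no pin lands on $v$. Then $P_i(w\one_{x_v=s})\geq r_i$. Ignoring the pins at $v$ and using $j\leq N$, we get
\[ P_j(w)\leq\sum_{l\leq j}\binom jlN^{-l}r_{j-l}\leq\sum_{l\leq j}\frac{r_{j-l}}{l!}. \]
Hence $\sum_je^{\de j}P_j(w)\leq e^{e}\sum_ie^{\de i}r_i$, and $e^e<16$.

(b) We have $\Eb P_j(w')=P_{j+\theta}(w)$ and $P_j(w)\leq1$. Therefore
\[ \Eb Z(w')\geq\frac1\de-\theta+e^{-\de\theta}\sum_{j=0}^Je^{\de j}P_j(w)\geq(1-\de\theta)Z(w). \]
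Now apply Markov's inequality to $Z(w)-Z(w')\geq0$.
\end{proof}

A \emph{mark} is a uniform random vertex or a uniform random half-edge. Consider a fixed number of independent marks of prescribed kinds. An \emph{assignment} $\al$ on a set of marks prescribes a tile for each vertex mark and a label for each half-edge mark in the set. Let $\one_\al$ be the indicator that $x$ agrees with it.

A nonempty assignment $\be$ is \emph{critical} for $w$ if $Z(w\one_\be)<\frac12Z(w\one_{\be'})$ for every proper restriction $\be'$ of $\be$. A \emph{chain} is a sequence $I_1,I_2,\ldots$ of disjoint sets of marks with the following property: each $I_r$ carries an assignment that is critical for $w\one_{\al}$, where $\al$ is some assignment on $I_1\cup\cdots\cup I_{r-1}$.

\begin{lemma} \label{lem:chain}
For every weight $w$, the probability that some chain contains more than $L$ marks is $\Oc(\de^{L})$.
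\end{lemma}

\begin{proof}
It suffices to show, for any weight, that $j$ given marks carry a critical assignment with probability $\Oc(\de^j)$. The lemma then follows by exposing $I_1,I_2,\ldots$ in turn and summing over the boundedly many choices of sets and assignments. We may assume that $\de$ is small.

Generate each mark together with a value from a random pin. For a half-edge mark, keep only one uniformly chosen coordinate of the pin. Given the mark, each possible value has probability at least $1/|F|$. So it is enough to bound the probability that these $j$ valued marks form a critical assignment. Put $m=\lfloor(2^{j+2}j\de)^{-1}\rfloor$. We show by induction on $i$ that, however $j-i$ of the valued marks are fixed, the conditional probability $\rho$ of being critical is at most $m^{-i}$. This is trivial for $i=0$.

For $i\geq1$, take $m$ independent copies of each of the $i$ free valued marks. Let $T$ count the ways to choose one copy of each and get a critical assignment. Then $\Eb T=m^i\rho$. Classifying pairs of choices by the copies they share, the induction hypothesis gives $\Eb T^2\leq\Eb T\,(\Eb T+2^i)$. If $T>0$, then imposing all $im$ underlying pins on top of the fixed marks reduces $Z$ by more than half. By Cauchy--Schwarz and Lemma~\ref{lem:Z}(b),
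\[ \frac{\Eb T}{\Eb T+2^i}\leq\Pb(T>0)\leq2\de im\leq2^{-j-1}. \]
This forces $\Eb T<1$, as required.
\end{proof}

Now we bring in the graph. Let $\psi\colon\Zb_{\geq0}\to[0,1]$. Let $u$ be a weight that depends only on $x_Y$, where $|Y|\leq\de N$. The data $\psi,u,Y$ are deterministic. For a graph $G$ and $m\geq0$, put
\begin{equation} \label{eq:w}
w^{(m)}(x)=\psi\big(\df(x)+m\big)\,u(x)\,\one_{x\text{ is a labeling of }G},\qquad w=w^{(0)}.
\end{equation}
A set $Q$ of defects of $x$ is \emph{neutral} if $\sum_{v\in Q}[x_v]\equiv|Q|[\si_0]$. The empty set is neutral.

\begin{definition}
A collar $(W_0,W)$ is \emph{$t$-pliable} if
\begin{equation} \label{eq:pliable}
Z\big(w^{(|Q|)}\one_{x_{W_0}=\zeta}\big)\geq e^{-t}Z\big(w\one_{x_W=\xi}\big)
\end{equation}
for every labeling $\xi$ of $W$, every neutral set $Q\subseteq W_0$ of defects of $\xi$, and every defect-free labeling $\zeta$ of $W_0$.
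\end{definition}

In words, at bounded cost we may prescribe the labels on $W_0$ and lower the total number of defects by $|Q|$.

\begin{proposition} \label{prop:pliable}
Fix $k,L,M$, and let $R=Lm_0+1$. There is a constant $t$ such that the following holds whenever $\de$ and $1/N$ are small enough, uniformly in $J,\psi,u,Y$. Let $S$ consist of $k$ independent uniform vertices. With probability $1-\Oc(\de^L)$, every collar of depth $R$ in $\Gc_{N,d}$ that satisfies \eqref{eq:around} and avoids $Y$ is $t$-pliable.
\end{proposition}

\begin{proof}
Given $S$, any $d$-regular multigraph has only $\Oc(1)$ collars satisfying \eqref{eq:around}. So we may fix $W_0\subseteq W$ disjoint from $Y$, and condition $G=\Gb_{N,d}$ on the exact set of pairs inside $W$, assuming that these form a collar. It suffices to prove, under this conditioning, that
\begin{equation} \label{eq:goal}
\Pb\big(G\text{ is simple and the collar is not $t$-pliable}\big)=\Oc(\de^L).
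\end{equation}

\emph{Cutting the graph.}
Take $K\geq M+L$ large enough for Lemma~\ref{lem:exchange}, with $d(2M+L)$ in place of $M$. Choose independent marks: $K$ vertices $v_1,\ldots,v_K$ and $K|A|$ half-edges. Put $U=W\cup\{v_1,\ldots,v_K\}$. Let $\Ec$ be the event that
\begin{itemize}
\item the $v_i$ are distinct and lie outside $W\cup Y$;
\item all edges of $G[U]$ lie in $G[W]$;
\item the marked half-edges belong to distinct edges with no end in $U$.
\end{itemize}
On $\Ec$, remove $U$ and cut the marked edges. This leaves a graph $G^\circ$ with some unpaired half-edges. We index them by a fixed set $X$ of \emph{slots}: one for each boundary half-edge of $W$, $d$ for each vertex mark, and two for each half-edge mark. Let $\iota(s)$ be the unpaired half-edge indexed by $s$. It is the former partner of a half-edge at $U$, or one half of a marked edge.

For $0\leq b\leq M$ and $p\in A^X$, let $z_b(p)$ be the value of $Z$ at the weight
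\begin{equation} \label{eq:z}
\psi\big(b+\#\{\text{defects outside }U\}\big)\,u(x)\,\one_{x\text{ is conjugate on the edges of }G^\circ}\prod_{s\in X}\one_{x(\iota(s))=\bar p_s}.
\end{equation}
Given $\Ec$, the $v_i$ and $G^\circ$, every bijection from $X$ to the unpaired half-edges comes from exactly one choice of $G$ and of the marked half-edges. So $\iota$ is a uniform bijection. Consequently, \emph{conditioned on $\Ec$, the law of the function $z_b$ is invariant under all permutations of $X$.}

\begin{claim*}
There is a constant $C$ such that the following holds on $\Ec$, outside an event of probability $\Oc(\de^L)$. For each $b\leq M$ and all but at most $C$ integers $n$, the function $\chi_{b,n}(p)=\one_{z_b(p)\geq e^n}$ is $(L,K)$-tame.
\end{claim*}

Fix $b$, a family of at most $K$ disjoint ordered pairs and $d$-tuples of slots, and a pattern $q$ on the remaining slots. There are $\Oc(1)$ such choices. So it suffices to verify the tameness condition, for all but $\Oc(1)$ values of $n$, at the patterns that extend $q$ and make every member of the family a cell. By permutation invariance, we may assume that the family consists of the slots of some set $\Mc$ of marks.

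Condition on $G$ and on the marks outside $\Mc$, assuming that these do not already violate $\Ec$. Define a weight $w'$ as in \eqref{eq:z}, but remove or cut only $W$ and the marks outside $\Mc$, and impose only $q$. The marks in $\Mc$ are still independent and uniform. By Lemma~\ref{lem:chain}, we may assume that every chain for $w'$ contains at most $L$ of them.

For an assignment $\al$ on a subset of $\Mc$, put $f(\al)=Z(w'\one_\al)$. The assignments on all of $\Mc$ correspond exactly to the patterns $p$ under consideration. For these, on $\Ec$, Lemma~\ref{lem:Z}(a) gives
\[ 16^{-K}z_b(p)\leq f(\al)\leq z_b(p). \]
Discard the $\Oc(1)$ integers $n$ for which some $\log f(\al)$, with $\al$ partial or complete, lies in $[n-4K,n)$. For any other $n$, call $\al$ \emph{alive} if $f(\al)\geq e^n$, and \emph{dead} otherwise. A dead assignment has $f(\al)<e^{n-4K}$. Thus a complete assignment is alive if and only if $\chi_{b,n}(p)=1$.

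Suppose that a complete assignment $\al$ is dead. A minimal dead restriction of it is empty or critical, so it involves at most $L$ marks. All its extensions are dead.

Suppose instead that $\al$ is alive, and start with $I=\emptyset$. As long as $\al_I$ has a dead extension, choose a minimal $\be$ such that $\al_I\cup\be$ is dead, and add the marks of $\be$ to $I$. Since $\al_I$ is alive, $\be$ is nonempty and critical for $w'\one_{\al_I}$. The sets added form a chain, so the process ends with $|I|\leq L$ and with every extension of $\al_I$ alive.

In both cases at most $L$ cells determine the value of $\chi_{b,n}$. This proves the claim.

\emph{Rewriting the collar.}
A \emph{filling} $\al$ consists of a labeling of $W$, an arbitrary tuple in $A^d$ for each $v_i$, and a label for each marked half-edge. On $\Ec$ it determines a pattern $p(\al)\in A^X$. If it has $b-m$ defects, where $0\leq m\leq b\leq M$, then Lemma~\ref{lem:Z}(a) gives
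\begin{equation} \label{eq:fill}
16^{-M-K}z_b(p(\al))\leq Z\big(w^{(m)}\one_\al\big)\leq z_b(p(\al)).
\end{equation}

Fix a simple $G$ for which \eqref{eq:pliable} fails for some $\xi,Q,\zeta$, and let $b=\df(\xi)$. Let $\al$ be the filling that puts $\xi$ on $W$, the tile $\si_0$ on every $v_i$, and each label on $K$ of the marked half-edges. Generating the marks from pins as in Lemma~\ref{lem:chain}, we see from Lemma~\ref{lem:Z}(b) that
\begin{equation} \label{eq:half}
Z(w\one_\al)\geq\tfrac12Z(w\one_{x_W=\xi})
\end{equation}
with probability $1-\Oc(\de)$. The event $\Ec$ has probability $1-\Oc(\de+1/N)$. So both hold for at least half of the choices of marks. We show that for large $t$ the conclusion of the claim fails for all these choices, which implies \eqref{eq:goal}.

Suppose that it holds, and let $p=p(\al)$. Choose an integer $n$ with
\[ \log z_b(p)-C-1\leq n\leq\log z_b(p) \]
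for which $\chi_{b,n}$ is tame. Let $B$ consist of the slots of $W$ and of $v_1,\ldots,v_{M+L}$. The marked edges supply $K$ copies of each label outside $B$, so Lemma~\ref{lem:exchange} yields a set $I\subseteq B$ with $|I|\leq L$. Let $\xi'$ be the extension of $\zeta$ given by Lemma~\ref{lem:tree}, which agrees with $\xi$ on the boundary half-edges in $I$.

Each defect of $\xi$ survives in $\xi'$, or belongs to $Q$, or does neither. There are at most $M$ defects of the third kind. Copy their tuples onto distinct vertices among $v_1,\ldots,v_{M+L}$ that have no slot in $I$, and replace $\xi$ by $\xi'$. The resulting filling $\al'$ has $b-|Q|$ defects, and $p(\al')$ differs from $p$ only on $B\sm I$.

The vector $[p(\al)]$ equals $\sum_{v\in U}[\al_v]$, minus a term $[a,\bar a]$ for each edge of $G[W]$, plus such a term for each marked edge. The multiset of defective tuples has changed only by the loss of the neutral set $Q$. Hence $[p(\al')]\equiv[p]$, and Lemma~\ref{lem:exchange} gives $z_b(p(\al'))\geq e^n$. By \eqref{eq:fill} and \eqref{eq:half},
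\[ Z\big(w^{(|Q|)}\one_{x_{W_0}=\zeta}\big)\geq Z\big(w^{(|Q|)}\one_{\al'}\big)\geq\tfrac12\,16^{-M-K}e^{-C-1}Z(w\one_{x_W=\xi}). \]
For a large constant $t$ this contradicts the failure of \eqref{eq:pliable}.
\end{proof}

\section{Proof of the main theorem} \label{sec:main}

Let $\Pi$ be flexible, and hence mixing, and let $N$ be admissible. Admissibility enters only through the next lemma.

\begin{lemma} \label{lem:neutral}
There are $k$ and $c_0>0$, depending only on $\Pi$, with the following property. If a labeling has more than $\gamma N$ defects, then $k$ independent uniform vertices contain a nonempty neutral set of defects with probability at least $(c_0\gamma)^k$.
\end{lemma}

\begin{proof}
Counting by edges and using \eqref{eq:adm}, we have $\sum_v[x_v]\equiv\frac{dN}2[a,\bar a]\equiv N[\si_0]$. So the set of all defects is neutral. Removing a neutral subset from a neutral set leaves a neutral set. Hence the defects can be partitioned into minimal nonempty neutral sets.

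The multisets of tuples that can occur on such sets form an antichain under inclusion, so by Dickson's lemma there are finitely many. Let $k$ bound their sizes. One of them, say $\{s_1,\ldots,s_m\}$, occurs on at least $c_0\gamma N$ parts. Order each of these parts accordingly. It is enough that, for each $i\leq m$, the $i$-th random vertex is the $i$-th member of one of these parts.
\end{proof}

Fix this $k$, and set $L=100k+1$ and $R=Lm_0+1$. Take $M\geq d^{R+1}$ from Lemma~\ref{lem:collar} and $t$ from Proposition~\ref{prop:pliable}. We call a graph \emph{clean} if it is $M$-sparse and has no cycle of blocked length.

We call a graph \emph{$(\de,J,D)$-good} if, with probability at least $1/2$ over $J$ random pins, some labeling with at most $D$ defects obeys all but at most $\de^2J$ of them. Let $\one_{\leq D}$ be the indicator of the labelings of the graph with at most $D$ defects. For a good graph and $s=\lfloor\de^2J\rfloor$, a union bound gives $\binom JsP_{J-s}(\one_{\leq D})\geq1/2$. Also $\log\binom Js\leq\de^2J\log(e/\de^2)$. For small $\de$ and $J\geq\de^{-7}$ it follows that
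\begin{equation} \label{eq:rich}
Z(\one_{\leq D})\geq e^{3\de J/4}.
\end{equation}

\begin{lemma} \label{lem:step}
Let $\de$ be sufficiently small, let $\de^{-7}\leq J\leq N$, and let $D\leq\de^2J$. Put
\[ J'=\lceil\de^6J\rceil\quad\text{and}\quad D'=\min\{D,\de^{100}N\}. \]
The probability that $\Gc_{N,d}$ is clean and $(\de,J,D)$-good, but not $(\de^2,J',D')$-good, is $\Oc(\de)$.
\end{lemma}

\begin{proof}
Throughout the proof, $Z$ has the parameters $\de$ and $J$.

\emph{Removing defects.}
We first show that, outside an event of probability $\Oc(\de)$, a clean good graph satisfies
\begin{equation} \label{eq:fewer}
Z(\one_{\leq D'})\geq e^{\de J/2}.
\end{equation}
By \eqref{eq:rich} we may assume that $D'=\de^{100}N$. Use the weight \eqref{eq:w} with $\psi(j)=\de^{Lj}$, $u=1$ and $Y=\emptyset$. For a good graph,
\[ Z(w)\geq\de^{LD}e^{3\de J/4}\geq2e^{\de J/2}. \]
If \eqref{eq:fewer} fails, then subadditivity gives $Z(w\one_{\df(x)>D'})\geq Z(w)/2$.

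Let $S$ consist of $k$ independent uniform vertices. Let $\Nc_S$ be the set of labelings for which $S$ contains a nonempty neutral set of defects, and put $\rho=(c_0\de^{100})^k$. The expectation of a maximum is at least the maximum of the expectations, so Lemma~\ref{lem:neutral} gives $\Eb_SZ(w\one_{\Nc_S})\geq\rho Z(w)/2$. Since $Z(w\one_{\Nc_S})\leq Z(w)$, with probability at least $\rho/4$ over $S$ we have $Z(w\one_{\Nc_S})\geq\rho Z(w)/4$.

For such an $S$, take the collar from Lemma~\ref{lem:collar}; its inner set $W_0$ has a defect-free labeling. By subadditivity, some labeling $\xi$ of $W$ with a nonempty neutral set of defects in $S$ satisfies $Z(w\one_{x_W=\xi})\geq\rho|A|^{-dM}Z(w)/4$. If the collar were $t$-pliable, we would get
\[ \frac1\de+\de^LZ(w)\geq\frac14e^{-t}|A|^{-dM}c_0^k\,\de^{L-1}Z(w). \]
This is false for small $\de$, because $Z(w)\geq\exp(\de^{-6}/2)$. So whenever a clean good graph violates \eqref{eq:fewer}, a proportion $\rho/4$ of the sets $S$ have a collar that is not pliable. By Proposition~\ref{prop:pliable}, this has probability $\Oc(\de^L/\rho)=\Oc(\de)$.

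\emph{Improving the accuracy.}
Now take $\psi(j)=\one_{j\leq D'}$ and draw $J'$ random pins. Let $w_i$ be the weight \eqref{eq:w} with
\[ u(x)=\exp\big(-\de^{-10}\cdot\#\{\text{pins among the first $i$ that $x$ disobeys}\}\big). \]
Here $Y$ is the set of vertices of the first $i$ pins, so $|Y|\leq2\de^6N$. The loss $\Delta_i=\log Z(w_i)-\log Z(w_{i+1})$ always lies in $[0,\de^{-10}]$.

Condition on the first $i$ pins, and let $(v,\si)$ be the next one. With probability $1-\Oc(1/N+\de^6+\de^L)=1-\Oc(\de^6)$ over the graph and $v$, the $R$-neighborhood of $W_0=\{v\}$ is a collar that avoids $Y$ and is $t$-pliable. In that case, \eqref{eq:pliable} with $Q=\emptyset$, $\zeta=\si$ and the best $\xi$ gives $\Delta_i\leq t+dM\log|A|$. Therefore
\[ \Eb\Delta_i=\Oc(\de^{-4})\quad\text{and}\quad\Eb\sum_{i<J'}\Delta_i=\Oc(\de^2J). \]
By Markov's inequality, outside a set of graphs of probability $\Oc(\de)$, the total loss is at most $\de J/4$ for at least half of the choices of pins. For these choices, \eqref{eq:fewer} gives
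\[ e^{\de J/4}\leq Z(w_{J'})\leq\frac1\de+(J+1)e^{\de J}\max_xw_{J'}(x). \]
As $\de J\geq J^{6/7}$, it follows that $\max_xw_{J'}(x)\geq e^{-\de J}$. Thus some labeling with at most $D'$ defects disobeys at most $\de^{11}J\leq\de^4J'$ pins. The graph is $(\de^2,J',D')$-good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a small $\de_0>0$. Let $c$ be given by Definition~\ref{def:flex} for $\eps=\de_0^2/2$, and take $\gamma=\min\{\de_0^{50},c^2/4\}$. With $J_0=\lfloor cN\rfloor$ and $D_0=\gamma N$, the graph is $(\de_0,J_0,D_0)$-good with probability at least $1-\de_0^2$. Define
\[ \de_{i+1}=\de_i^2,\qquad J_{i+1}=\lceil\de_i^6J_i\rceil,\qquad D_{i+1}=\min\{D_i,\de_i^{100}N\}. \]
By induction, $J_i\geq\de_i^6J_0$ and $D_i\leq\min\{\gamma,\de_i^{50}\}N$. For large $N$ this gives
\[ D_i\leq\sqrt\gamma\,\de_i^{25}N\leq\de_i^2J_i. \]
Let $i^*$ be the first index with $\de_{i^*}<N^{-1/50}$. For $i\leq i^*$ we have $\de_i\geq N^{-1/25}$, and so $\de_i^7J_i\geq\de_i^{13}J_0\geq1$.

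Lemma~\ref{lem:step} therefore applies at every step. The probability that the graph is clean but not $(\de_{i^*},J_{i^*},D_{i^*})$-good is $\Oc(\sum_i\de_i)=\Oc(\de_0)$. Since $D_{i^*}<1$, a graph that is good for these parameters has a solution. As $\de_0$ is arbitrary and $\Gc_{N,d}$ is a.a.s.\ $M$-sparse, this proves the characterization. The limiting probability follows from Lemma~\ref{lem:mixing} and the Poisson law for short cycles.

For the last assertion, take $\de=\de_{i^*}$, $J=J_{i^*}$, and let $w$ be the indicator of the solutions. Apply Lemma~\ref{lem:collar} and Proposition~\ref{prop:pliable} afresh, with $m$ in place of $k$ and $50(m+1)$ in place of $L$. Let $r$ be the resulting bound on the size of the collars. The failure probability in the proposition is now $\Oc(N^{-m-1})$. So a.a.s.\ every nonempty set $S$ of at most $m$ vertices has a pliable collar $(W_0,W)$ inside its $r$-neighborhood. For a good graph and any defect-free labeling $\zeta$ of $W_0$, inequalities \eqref{eq:pliable} and \eqref{eq:rich} give
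\[ Z(w\one_{x_{W_0}=\zeta})=\Omega\big(e^{3\de J/4}\big)>1/\de=Z(0). \]
Hence some solution extends $\zeta$.
\end{proof}

\section{Flexibility of specific rules} \label{sec:specific}

\subsection{Factors of iid} \label{sec:fiid}

\begin{proposition} \label{prop:fiid}
If $\Pi$ has a factor of iid solution on $T_d$ in which every tile has positive probability, then $\Pi$ is flexible.
\end{proposition}

\begin{proof}
Let $\mu$ be the law of the tile at the root, and let $\eta=|F|\min_\si\mu(\si)$. Let $\phi_r$ guess the most likely label of each half-edge at the root from the seeds within distance $r$. By martingale convergence, the probability $\eps_r$ that some guess is wrong tends to $0$.

Put iid seeds on $\Gc_{N,d}$ and apply $\phi_s$, with $s\geq r$, wherever the $s$-ball is a tree. Label an edge arbitrarily if its two guesses are missing or not conjugate. The resulting labeling $x$ has $\Oc(\eps_s)N+o(N)$ defects in expectation.

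Choose $n=\lceil2cN/\eta\rceil$ independent uniform vertices. In expectation, all but a proportion $\Oc(cd^{2r})+o(1)$ of their $r$-balls are trees disjoint from the other balls. At the centers of these balls, the values of $\phi_r$ are independent, with law within $\eps_r$ of $\mu$. We can therefore couple the seeds with $n$ independent samples from $\mu$, independent of the graph and the chosen vertices, so that $x$ disagrees with
\[ \Oc(\eps_r+\eps_s+cd^{2r})\,cN+o(N) \]
of them in expectation. Keep a sample $\si$ with probability $\eta/(|F|\mu(\si))$. The samples kept are random pins, and a.a.s.\ there are at least $cN$ of them. Given $\eps$, choose $r$ large and then $c$ small. Given $\gamma$, choose $s$ large. Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fiid}]
Let $r\geq1$ be the radius of the problem, and take its factor of iid solution. Deleting an edge $vv'$ leaves two rooted labeled trees. Label the half-edge at $v$ by the ordered pair of their isomorphism types up to depth $r$, and let conjugation reverse the pair. Let $A$ and $F$ consist of the labels and tuples that occur with positive probability. This rule is flexible by Proposition~\ref{prop:fiid}.

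In a solution of the rule, each tile specifies a label for its vertex. By induction on $j\leq r$, the labeled depth-$j$ tree behind each half-edge has the declared type, provided that the girth exceeds $2r+1$. So every $r$-ball is a permitted one.

Finally, the tile probabilities give a real solution of \eqref{eq:adm} with $N=1$. Hence there is a rational solution, and all multiples of some $m$ are admissible. Take $g>2r+1$ larger than every blocked length. The event that the girth is at least $g$ has positive limiting probability, so Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Moment conditions}
Exponentially many nearly independent approximate solutions are enough for flexibility, wherever they come from.

\begin{proposition} \label{prop:many}
Let $\nu$ have support $F$. Suppose that for every $s>0$ there is $b>0$ such that, with probability $e^{-o(N)}$, the multigraph $\Gb_{N,d}$ has a nonempty set $\Xc$ of labelings with the following properties. All of them have type $\nu+o(1)$. The proportion of ordered pairs whose joint type differs from $\nu\otimes\nu$ by more than $s$ in some entry is at most $e^{-bN}$. Then $\Pi$ is flexible.
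\end{proposition}

\begin{proof}
Fix such a multigraph and take $n=\lfloor cN\rfloor$ random pins $(v_i,\si^i)$. Let $T$ be the average over $x\in\Xc$ of $\prod_i\one_{x_{v_i}=\si^i}/\nu(\si^i)$. Then $\Eb T=e^{o(N)}$. Writing $\lambda_{x,x'}$ for the joint type and $C=\max_\si\nu(\si)^{-2}$, we have
\[ \Eb T^2=\frac1{|\Xc|^2}\sum_{x,x'}\Big(\frac1{|F|}\sum_{\si\in F}\frac{\lambda_{x,x'}(\si,\si)}{\nu(\si)^2}\Big)^n\leq(1+Cs)^n+e^{-bN}C^n. \]
If $c$ is small in terms of $b$, it follows that $\Pb(T>0)\geq e^{-2Csn}$.

The least number of pins disobeyed by a member of $\Xc$ changes by at most $1$ when one pin is changed, and it vanishes when $T>0$. By the bounded differences inequality, it is at most $2\sqrt{Cs}\,n$ with probability $1-o(1)$. Choose $s$ so that this bound is at most $\eps n/2$.

Now let the multigraph vary as well, and consider the minimum over all its labelings of
\[ \df(x)+\max\big\{0,\ \#\{\text{pins disobeyed by }x\}-\eps n/2\big\}. \]
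We have shown that this minimum is $o(N)$ with probability $e^{-o(N)}$. It changes by $\Oc(1)$ when two edges are switched or a pin is changed. By Azuma's inequality for pairings \cite{Wormald}, deviations of order $N$ from its mean are exponentially unlikely. So it is $o(N)$ a.a.s., in $\Gb_{N,d}$ and hence in $\Gc_{N,d}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:moment}(a)]
Round $N\nu$ to integers and alter $\Oc(1)$ labels so that the half-edges can be matched into conjugate pairs. Let $\Xc$ be the set of labelings of $\Gb_{N,d}$ of the resulting type. By \eqref{eq:count}, $\Eb|\Xc|=e^{N\Sigma(\nu)+o(N)}$.

Every limit of joint types is a coupling $\lambda$ of $\nu$ with itself for which $\lambda_1$ is invariant under conjugation. Symmetrizing $\lambda$ keeps $\lambda_1$ and strictly increases the entropy, unless $\lambda$ is already symmetric. So (a) makes $\nu\otimes\nu$ the unique maximizer of $\Sigma$ among all these couplings.

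By \eqref{eq:count} and compactness, $\Eb|\Xc|^2\leq e^{2N\Sigma(\nu)+o(N)}$. Moreover, for each $s$ there is $b>0$ such that the expected number of pairs farther than $s$ from $\nu\otimes\nu$ is at most $e^{N(2\Sigma(\nu)-3b)}$. The Paley--Zygmund inequality gives $|\Xc|\geq\Eb|\Xc|/2$ with probability $e^{-o(N)}$. By Markov's inequality, the number of far pairs exceeds $e^{N(2\Sigma(\nu)-2b)}$ with probability at most $e^{-bN}$. So Proposition~\ref{prop:many} applies.
\end{proof}

Part (b) combines an equality case of Banach's theorem on symmetric multilinear forms \cite{Banach} with the duality between Brascamp--Lieb and entropy inequalities \cite{CC}. Norm inequalities were used to reduce second moments to first moments in \cite{GSV}.

\begin{proof}[Proof of Corollary~\ref{cor:moment}(b)]
Let $m$ be the maximum of $T(f_1,\ldots,f_d)=\Eb_\nu\prod_if_i(\si_i)$ over unit vectors of $L^2(\nu_1)$. It is attained at nonnegative functions. We claim that every nonnegative maximizer is \emph{diagonal}, that is, $f_1=\cdots=f_d$. In particular, $m=1$ by \eqref{eq:first}.

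First let $(h,\ldots,h)$ be a nonnegative maximizer, and consider the symmetric bilinear form $T_h=T(\cdot,\cdot,h,\ldots,h)$. The second-order condition at the maximum gives $(d-1)T_h(g,g)\leq m\|g\|^2$ for $g\perp h$. So $m$ is a simple eigenvalue of $T_h$. If $g$ were an eigenvector for $-m$, then $|g|$ would be a multiple of $h$. Moreover, $g$ would have opposite signs on any two entries of a tile whose entries lie in the support of $h$. Such a tile exists and $d\geq3$, so this is impossible.

At a maximizer with $f_1\neq f_2$, the form $T(\cdot,\cdot,f_3,\ldots,f_d)$ has eigenvectors $f_1\pm f_2$ with eigenvalues $\pm m$. So non-diagonal nonnegative maximizers cannot converge to a diagonal one, and they form a compact set. If it is nonempty, take a member with the largest $\sum_i\Eb_{\nu_1}f_i$, say with $f_1\neq f_2$. Replacing both $f_1$ and $f_2$ by their normalized sum gives a maximizer for which this sum is larger. It must be diagonal, say $(h,\ldots,h)$. But then $T_h$ has the eigenvalue $-m$. This contradiction proves the claim.

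Let $\rho$ be any distribution on $F$, with marginals $\rho^{(i)}$, and put $f_i=(\rho^{(i)}/\nu_1)^{1/2}$. The variational inequality for relative entropy gives
\[ \frac12\sum_iD(\rho^{(i)}\|\nu_1)=\Eb_\rho\sum_i\log f_i(\si_i)\leq D(\rho\|\nu)+\log T(f_1,\ldots,f_d)\leq D(\rho\|\nu), \]
with equality only if all $\rho^{(i)}$ coincide. Let $(\si,\si')$ be distributed as a balanced coupling $\lambda$, and apply this to the law of $\si'$ given $\si$. In terms of mutual information we obtain
\[ I(\si;\si')\geq\frac12\sum_iI(\si;\si'_i)\geq\frac d2I(\si_1;\si'_1). \]
The difference between the two ends is $2\Sigma(\nu)-\Sigma(\lambda)$. Suppose that it vanishes. Then the law of $\si'_i$ given $\si$ is the same for all $i$, and it equals $\kappa(\si_i)$, where $\kappa(a)$ is the law of $\si_1'$ given $\si_1=a$. By the connectivity assumption $\kappa$ is constant. Hence $I(\si_1;\si'_1)=0$, so $I(\si;\si')=0$ and $\lambda=\nu\otimes\nu$. Thus (a) holds.
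\end{proof}

\subsection{Path decompositions}

\begin{proof}[Proof of Corollary~\ref{cor:paths}]
If $d$ is odd, then every vertex is an end of some path. So $dN/\ell\geq N$ is necessary.

Conversely, suppose that $d$ is even or $\ell\leq d$. Let $A=\{0,\ldots,\ell-1\}$ and $\bar a=\ell-1-a$. A \emph{random pair} is $(0,0)$ with probability $q$, and otherwise it is $(a,\ell-a)$ with $a$ uniform on $\{1,\ldots,\ell-1\}$. Take $\lfloor d/2\rfloor$ independent random pairs, add a single $0$ if $d$ is odd, and permute the entries uniformly. Call the resulting law $\nu$, and let $F$ be its support. By our assumption we can choose $q\in[0,1)$ so that the expected number of zeros is $d/\ell$. Then $\nu_1$ is uniform, so $\nu$ is balanced. Every nonzero label shares a tile with $0$.

Given $f\geq0$, let $y$ be the mean of $f^2$ at one entry of a random pair. By Cauchy--Schwarz, each pair contributes a factor of at most $y$ to the left side of \eqref{eq:first}. For even $d$ this proves \eqref{eq:first}. For odd $d$ it follows from the inequality of arithmetic and geometric means:
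\[ f(0)\,y^{(d-1)/2}\leq\Big(\frac{f(0)^2+(d-1)y}d\Big)^{d/2}. \]
So the rule is flexible by Corollary~\ref{cor:moment}(b).

In a solution, match the labels $a$ and $\ell-a$ at each vertex, for $a\geq1$. This splits the edges into trails of length $\ell$, whose successive edges leave their initial vertices with labels $0,1,\ldots,\ell-1$. Conversely, label $dN/(2\ell)$ disjoint paths in this way. Their inner vertices give pairs $(a,\ell-a)$, and their ends give $dN/\ell$ zeros. These can be grouped into $N$ tiles, using for odd $d$ that $dN/\ell-N$ is even and nonnegative. So $N$ is admissible.

It remains to make sure that the trails are paths. Orient a cycle, and label each of its edges $0$ at the tail and $\ell-1$ at the head. This extends to tiles, so no length is blocked. Given $\eps>0$, there is $m$ such that with probability at least $1-\eps$ the cycles of length at most $\ell$ cover at most $m$ vertices. A.a.s.\ their neighborhoods of any fixed radius are disjoint and unicyclic, so the above labeling extends greedily to these neighborhoods. By the last part of Theorem~\ref{thm:main}, some solution labels all these cycles in this way. Every edge of such a cycle is then the first or last edge of its trail. A trail has only two such edges, so no trail contains a cycle. As $\eps$ is arbitrary, the proof is complete.
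\end{proof}

\end{document}
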